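\documentclass[a4paper,11pt]{article}

\usepackage{amssymb, amsmath}

\def\B{\mathbb{B}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}

\newtheorem{defn}{Definition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{remark}[defn]{Remark}

\newenvironment{proof}[1]{
  \trivlist \item[\hskip \labelsep{\it #1}]}{\hfill\mbox{$\square$}
  \endtrivlist}

\title{Degree bounds subpolynomial in the minimum for the Positivstellensatz and Hilbert's 17th problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a system of $m$ polynomial inequalities of degree $d$ in $n$ variables which is violated by at least $\varepsilon$ at every point of the unit ball has a Positivstellensatz certificate of degree $O_\theta\big(d^{O(1)}(n+m)^{O(1/\theta)}\varepsilon^{-\theta}\big)$ for every $0<\theta\le1$. As an application, we obtain the same kind of bound for the denominators in Hilbert's 17th problem for a form with minimum $\varepsilon$ on the sphere. This removes the fixed power of $1/\varepsilon$ from Reznick's bound and its successors, while keeping a polynomial dependence on the number of variables.
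\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_m\in\R[x_1,\dots,x_n]$ be such that the system $f_1\ge0,\dots,f_m\ge0$ has no solution in the closed unit ball $\B\subset\R^n$. By the Positivstellensatz of Krivine and Stengle (\cite{Kri}, \cite{Ste74}), this can be certified by an identity involving sums of squares. Similarly, by Artin's solution of Hilbert's 17th problem \cite{Artin}, a positive form becomes a sum of squares after multiplication by a suitable sum of squares. Our goal is to bound the degrees in these identities, which determine the size of the semidefinite programs that search for them (see \cite{Par}). Besides the number of variables and the degrees of the data, the natural parameter is a minimum $\varepsilon$: the least violation of the system, or the least value of the form on the unit sphere. Jeronimo, Perrucci and Tsigaridas \cite{JPT} proved an explicit lower bound for the nonzero minima of integer polynomials, and pointed to degree bounds as one of its uses. Such minima can be doubly exponentially small, so the way in which the degree depends on $\varepsilon$ is important.

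The general bounds in the literature are of two kinds. The bound of Lombardi, Perrucci and Roy \cite{LPR} does not involve $\varepsilon$, but it is a tower of five exponentials. The bounds of the second kind grow like a fixed power of $1/\varepsilon$. Reznick \cite{Rez} showed that a power of $x_1^2+\dots+x_n^2$ of degree $O(nd^2/\varepsilon)$ is a multiplier for a form of degree $d$ with values in $[\varepsilon,1]$ on the sphere, and Fang and Fawzi \cite{FF} reduced this to $O_d(n/\sqrt\varepsilon)$. For semialgebraic sets, see \cite{Sch} and \cite{HVZ}. All the bounds of the second kind come from certificates with a fixed denominator or with none. In that setting a power of $1/\varepsilon$ is in general necessary \cite{Ste96}, and the optimal orders have recently been announced in \cite{BGH}: $\varepsilon^{-1/4}$ for regular constraints, and $\varepsilon^{-1/2}$ up to logarithms for arbitrary ones.

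Here we show that, when the denominator is allowed to depend on the data, every fixed power of $1/\varepsilon$ can be beaten at a polynomial cost in the number of variables. For an absolute constant $C$, which may be taken larger from one statement to the next, we write
\begin{equation}\label{eq:D}
\mathcal D(N,d,\varepsilon)=(Nd)^{C}\exp\Big(C\sqrt{\ell\,\log(N\ell)}\Big),\qquad \ell=\log(3/\varepsilon).
\end{equation}
We prove the following:

\begin{theorem}\label{main}
Let $f_1,\dots,f_m\in\R[x_1,\dots,x_n]$ have degree at most $d$, where $d\ge2$, and absolute value at most $1$ on $\B$. Let $f_0=1-x_1^2-\dots-x_n^2$ and $0<\varepsilon\le1$. Assume that for every $x\in\B$ there is an index $i$ with $f_i(x)\le-\varepsilon$. Then there are sums of squares $\sigma_I\in\R[x_1,\dots,x_n]$ such that
$$-1=\sum_{I\subset\{0,\dots,m\}}\sigma_I\prod_{i\in I}f_i$$
and every term has degree at most $\mathcal D(n+m+1,d,\varepsilon)$.
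\end{theorem}

No regularity of the constraints is assumed, and the bound contains no constant depending on them. By the inequality of the arithmetic and geometric means, for every $0<\theta\le1$,
$$\mathcal D(N,d,\varepsilon)=O_\theta\big(d^{O(1)}N^{O(1/\theta)}\varepsilon^{-\theta}\big).$$

The proof has two parts. The complex solutions of a system without real solutions may be as close to real points as a power of $\varepsilon$. In the first part we construct rational maps which magnify this separation to $\varepsilon^{o(1)}$ and whose degree is only $\varepsilon^{-o(1)}$. They are obtained by repeatedly adjoining, as new coordinates, the derivatives of the equations with respect to the metric built so far. This process is reminiscent of N\'eron's smoothening (see \cite[Chapter 3]{BLR}) and of Yomdin's iterated reparametrizations \cite{Yom}. In the second part we turn the separation into a sum of squares by means of Skoda's division theorem \cite{Sko}. Brownawell \cite{Bro} used that theorem for the effective Nullstellensatz. Our multipliers come from Bergman kernels, as in the work of Catlin and D'Angelo \cite{CD} and Varolin \cite{Var} on the Hermitian analogue of Hilbert's problem.

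Our principal application is to Hilbert's 17th problem itself:

\begin{theorem}\label{hilbert}
Let $f\in\R[x_1,\dots,x_n]$, $n\ge2$, be a form of even degree $d\ge2$ such that $0<\varepsilon\le f\le1$ on the unit sphere. Then there is a positive definite form $\sigma$ of degree at most $\mathcal D(n,d,\varepsilon)$ such that both $\sigma$ and $\sigma f$ are sums of squares of forms.
\end{theorem}

For instance, for quartic forms with $\varepsilon=2^{-n}$ the degree is at most $\exp(O(\sqrt{n\log n}))$, whereas each of the bounds recalled above is at least exponential in $n$. We also deduce that the semidefinite lower bounds with free multipliers converge faster than every power of the degree, with constants polynomial in $n$ (Corollary \ref{rate}). For fixed $n$ and $d$, a bound independent of $\varepsilon$ is of course better once $\varepsilon$ is small enough. We do not obtain a bound which is both polynomial in $n$ and independent of $\varepsilon$ (see Remark \ref{open}).

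Section \ref{sec:main} contains the proof of Theorem \ref{main}: we define the magnifying maps, we study them in local charts, and we derive the certificate and its degree. Section \ref{sec:hilbert} deals with Theorem \ref{hilbert} and its consequences.

\section{Certificates of emptiness for a basic closed semialgebraic set}\label{sec:main}

We keep the hypotheses of Theorem \ref{main}. We add variables $y=(y_0,\dots,y_m)$, write $z=(x,y)$ and $N=n+m+1\ge3$, and set
$$F=(F_0,\dots,F_m),\qquad F_i=y_i^2-f_i(x).$$

For a complex vector $a$, we denote its Hermitian norm by $|a|$ and put $a\cdot a=\sum a_i^2$. A matrix $A$ is also regarded as a vector, so that $|A|$ is its Frobenius norm. Its operator norm is $\|A\|$, and $A^T$ is its transpose, without conjugation. The open ball of radius $\rho$ about $0$ in $\C^N$ is $B(\rho)$. A holomorphic map is called \emph{real} if it commutes with complex conjugation.

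\subsection{The magnifications}

Fix an integer $L\ge1$, to be chosen at the end of the proof. We use the following parameters:
\begin{itemize}
\item $\delta=\frac14\min\big\{d^{-2},\,(\varepsilon/(60Nd^2))^{1/L}\big\}$ and $r=L\,\lceil 2\log_2(1536NL/\delta)\rceil$;
\item for $0\le j\le L$,
$$\rho_j=\frac{\delta}{(768Nr)^{j}},\qquad \lambda_j=\frac{\rho_j}{16Nr},\qquad t_j=12N(4\delta)^j,\qquad \eta_j=\frac{4^{j-L}\rho_L^2}{22};$$
\item $c=(\eta_0/4N)^2$ and $t=\delta t_L/10$.
\end{itemize}
They satisfy
\begin{equation}\label{eq:param}
t_L\le\frac{\varepsilon}{5d^2}\qquad\hbox{and}\qquad 2^r\ge\frac2{\rho_L}.
\end{equation}
For the second inequality, let $r'=r/L$. Since $r'\ge4$, we have $2^{r'/2}\ge r'$, and hence $2^{r'}\ge1536NLr'/\delta=(2/\delta)\,768Nr$. It remains to take $L$-th powers.

We now define rational maps $\Phi_j$ on $\C^N$, together with common denominators $Q_j$ for their coordinates, all with real coefficients. Start with $\Phi_0(z)=z$ and $Q_0=1$. Given $\Phi_j$ and $Q_j$ with $j<L$, proceed as follows:
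\begin{itemize}
\item Let $J_j=D\Phi_j$ be the Jacobian matrix, and let $\Delta_j$ be the polynomial $\det(Q_j^4J_j^TJ_j)$.
\item For a vector-valued function $q$, let
$$\nabla_jq=Dq\,(J_j^TJ_j)^{-1}J_j^T.$$
This is the gradient of $q$ along the image of $\Phi_j$. It satisfies $Dq=(\nabla_jq)J_j$, and it does not depend on the local holomorphic coordinates used on $\C^N$. Regarding $\nabla_jq$ as a vector, we can iterate $\nabla_j$.
\item Let $u_{j,k}=\lambda_j^k\,\nabla_j^k(F/t_j)$ for $k\ge0$, and set
$$u_j=(u_{j,0},\dots,u_{j,r}),\qquad \Phi_{j+1}=(\Phi_j,u_j),\qquad Q_{j+1}=Q_j\Delta_j^{2r}.$$
\end{itemize}
The first $N$ coordinates of $\Phi_j$ are $z$. Hence $J_j^TJ_j$ is positive definite at real points and, by induction, $\Delta_j$ and $Q_j$ have no real zeros. The number of coordinates of $\Phi_j$ is very large, but it enters none of the estimates. Finally, let
$$G_j=(Q_{j+1},\,Q_{j+1}u_j)\quad(0\le j<L),\qquad G_L=(1,x,y_0),\qquad G_{L+1}=(1,z).$$

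The next lemma is proved in Section \ref{sec:bounds}.

\begin{lemma}\label{degrees}
For $0\le j\le L$, the entries of $(Q_j,Q_j\Phi_j)$ are polynomials of degree at most $d(10Nr)^j$.
\end{lemma}

We say that a complex vector $a$ is \emph{almost real} if $|a\cdot a|\ge(1-c)|a|^2$. This property is preserved when $a$ is multiplied by a nonzero complex number. We will need two elementary facts.

\begin{lemma}\label{almost}
If $(1,v)$ is almost real, then $|\im v|\le\sqrt c\,(1+|v|^2)$.
\end{lemma}

\begin{proof}{Proof.}
Write $a=(1,v)=p+iq$ with $p=(1,\re v)$ and $q=(0,\im v)$. Then
$$2c|a|^4\ge|a|^4-|a\cdot a|^2=4\big(|p|^2|q|^2-(p\cdot q)^2\big)\ge4|\im v|^2.$$
\end{proof}

\begin{lemma}\label{markov}
If $x\in\B$, $v\in\C^n$ and $|v|\le1/(2d^2)$, then $|f_i(x+v)-f_i(x)|\le4d^2|v|$ for $0\le i\le m$. Moreover, $|F|>t_L$ on $\R^N$.
\end{lemma}

\begin{proof}{Proof.}
Kellogg's inequality \cite{Kel} states that if a real polynomial of degree at most $d$ is bounded by $1$ on $\B$, then its gradient has norm at most $d^2$ on $\B$. Applying it $k$ times in the directions $\re v$ and $\im v$ gives $|D^kf_i(x)(v,\dots,v)|\le(2d^2|v|)^k$. The first assertion follows from Taylor's formula.

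Suppose that $(x,y)$ is real and $|F(x,y)|\le t_L$. Then $f_i(x)\ge-t_L$ for $0\le i\le m$. The case $i=0$ shows that there is $x'\in\B$ with $|x-x'|\le t_L$. By (\ref{eq:param}), $f_i(x')\ge-(1+4d^2)t_L>-\varepsilon$ for every $i$, against the hypothesis.
\end{proof}

\subsection{Charts and real points}\label{sec:charts}

We will show that the vectors $G_j(z)$ cannot all be almost real at an approximate complex zero $z$ of $F$. If they were, $z$ would lie, for each $j$, in a chart with a real center on which $|F|\le t_j$. The important point is that the radius of these charts only decreases by the factor $768Nr$ at each step, while $t_j$ decreases by the factor $1/(4\delta)$, which can be much larger.

\begin{defn}
A \emph{chart of level $j$} is a real holomorphic map $\psi:B(\rho_j)\to\{Q_j\ne0\}$ for which there is a real matrix $U$ with $N$ orthonormal columns such that
$$\Phi_j(\psi(w))=\Phi_j(\psi(0))+Uw+h(w),\qquad U^Th(w)=0,\qquad\|Dh(w)\|\le\tfrac14$$
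for every $w\in B(\rho_j)$. The chart is \emph{small} if $|F\circ\psi|\le t_j$ on $B(\rho_j)$.
\end{defn}

In the next two lemmas, $j<L$ and $\psi$ is a small chart of level $j$. The differential of $\Phi_j\circ\psi$ is injective, so $D\psi$ is invertible. We use $w$ as coordinates, and identify each function with its composition with $\psi$. We omit the index $j$ from $\rho_j$, $\lambda_j$, $\nabla_j$, $\Phi_j$ and $u_j$, and we write $\Phi'=\Phi_{j+1}$, $J=D\Phi$ and $J'=D\Phi'$.

We have $J=U+Dh$ and $J^TJ=I+Dh^TDh$. The latter matrix is invertible, and its inverse has norm at most $16/15$. Therefore $Q_{j+1}$ does not vanish on the image of $\psi$, and all the $u_{j,k}$ are real holomorphic maps on $B(\rho)$. With $W=(J^TJ)^{-1}J^T$, we get, for $v\in\C^N$,
\begin{equation}\label{eq:basic}
\|J\|\le\tfrac54,\qquad\|W\|\le2,\qquad\|JW\|\le2,\qquad|v|\le|Jv|\le|J'v|.
\end{equation}

We first bound the curvature of the image of $\Phi'$. The second derivatives of $u$ may be of order $\rho^{-2}$. However, all of them except those of $u_{j,r}$ are controlled by first derivatives of $\Phi'$, and those of $u_{j,r}$ are negligible.

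\begin{lemma}\label{curvature}
We have $|u|\le2$ on $B(\rho/2)$. At each point of $B(\rho/4)$ there are bilinear maps $\Gamma$ and $\Theta$ such that, for $v,v'\in\C^N$,
$$D^2\Phi'(v,v')=J'\,\Gamma(v,v')+\Theta(v,v'),\qquad|\Theta(v,v')|\le\frac3\lambda\,|J'v|\,|J'v'|.$$
\end{lemma}

\begin{proof}{Proof.}
If $q$ is holomorphic and $|q|\le a$ on $B(s)$, where $s\le\rho$, then Cauchy's inequality and (\ref{eq:basic}) give $|\nabla q|\le2\sqrt N\,a/(s-s')$ on $B(s')$ for $s'<s$. We apply this $r+1$ times, starting from $|F/t_j|\le1$ and reducing the radius by $\rho/(2r+2)$ each time. Since $4\sqrt N(r+1)/\rho\le1/(2\lambda)$, we obtain
\begin{equation}\label{eq:jets}
|u_{j,k}|\le2^{-k}\quad\hbox{on }B(\rho/2),\qquad0\le k\le r+1.
\end{equation}
In particular $|u|\le2$ there.

Differentiating the identity $D\Phi'\,v'=(\nabla\Phi')Jv'$ in the direction $v$, and using $\nabla\Phi'=J'W$, we get the required decomposition with
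$$\Gamma(v,v')=W\,D^2\Phi(v,v'),\qquad\Theta(v,v')=(D_v\nabla\Phi')\,Jv'.$$
It suffices to show that $\|D_v\nabla\Phi'\|\le3|J'v|/\lambda$ on $B(\rho/4)$. The rows of $\nabla\Phi'$ form three blocks:
$$JW,\qquad\lambda^{-1}(u_{j,1},\dots,u_{j,r}),\qquad\lambda^{-1}u_{j,r+1}.$$
For the first one, Cauchy's inequality gives $\|D_v(JW)\|\le3|v|/\rho\le|v|/\lambda$. For the second one, $u_{j,1},\dots,u_{j,r}$ are among the coordinates of $\Phi'$, so $|D_v(u_{j,1},\dots,u_{j,r})|\le|J'v|$. For the third one, (\ref{eq:jets}) and (\ref{eq:param}) give $|D_vu_{j,r+1}|\le2^{1-r}|v|/\rho\le|v|$. We conclude by (\ref{eq:basic}).
\end{proof}

\begin{lemma}\label{newchart}
Let $a\in\R^N$ with $|a|\le\rho/8$. Let $U'$ be a real matrix whose columns form an orthonormal basis of the range of $J'(a)$, and let $\pi=U'^T(\Phi'-\Phi'(a))$. Then there is a real holomorphic map $\chi:B(\rho_{j+1})\to B(\rho/4)$ such that $\chi(0)=a$, $\pi\circ\chi$ is the identity, and $\psi\circ\chi$ is a chart of level $j+1$.
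\end{lemma}

\begin{proof}{Proof.}
Where $D\pi=U'^TJ'$ is invertible, let $Y=(D\pi)^{-1}$ and $A=J'Y-U'$. Then $U'^TA=0$ and $A(a)=0$. Let $\Omega\subset B(\rho/4)$ be the open set where $D\pi$ is invertible and $\|A\|<1/4$. On $\Omega$ we have, by (\ref{eq:basic}),
\begin{equation}\label{eq:Y}
\|Y\|\le\|J'Y\|\le\tfrac54.
\end{equation}
The derivative of $A$ is
$$D_vA=(I-J'YU'^T)\,(D_vJ')\,Y.$$
The operator $I-J'YU'^T=(I-U'U'^T)-AU'^T$ has norm at most $5/4$, and it vanishes on the range of $J'$. So the term $J'\Gamma$ in Lemma \ref{curvature} does not contribute, and on $\Omega$
\begin{equation}\label{eq:A}
\|D_{Y\xi}A\|\le\Big(\frac54\Big)^3\,\frac3\lambda\,|\xi|\le\frac6\lambda\,|\xi|\qquad(\xi\in\C^N).
\end{equation}

Let $|\xi|<\rho_{j+1}=\lambda/48$, and consider in $\Omega$ the differential equation $\dot w=Y(w)\xi$ with $w(0)=a$. As long as the solution exists and $0\le s\le1$, (\ref{eq:Y}) and (\ref{eq:A}) give
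$$|w(s)|\le\tfrac{3}{16}\rho,\qquad\|Y(w(s))\|\le\tfrac54,\qquad\|A(w(s))\|\le\tfrac18.$$
These conditions define a compact subset of $\Omega$, so the solution exists up to $s=1$. Let $\chi(\xi)=w(1)$. The map $\chi$ is real and holomorphic. Since $\pi(w(s))=s\xi$, we have $\pi(\chi(\xi))=\xi$, and hence $D\chi=Y\circ\chi$. It follows that $h'(\xi)=\Phi'(\chi(\xi))-\Phi'(a)-U'\xi$ satisfies $U'^Th'=0$ and $Dh'=A\circ\chi$, as required.
\end{proof}

We can now prove the separation property of the magnifications.

\begin{proposition}\label{separation}
If $z\in\C^N$ and $|F(z)|\le t$, then at least one of the vectors $G_0(z),\dots,G_{L+1}(z)$ is not almost real.
\end{proposition}

\begin{proof}{Proof.}
Suppose that all of them are almost real. We show by induction on $j\le L$ that there is a small chart $\psi$ of level $j$ such that $z=\psi(w)$ for some $w$ with $|w|\le\eta_j$. For $j=L$, the real point $\psi(0)$ then contradicts Lemma \ref{markov}.

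Let $j=0$, and write $z=(x,y)$ and $z'=(x,y_0)$. We have $z'\cdot z'=1+F_0(z)$. Since $(1,z')$ is almost real and $c,t\le\delta/10$,
$$1+|z'|^2\le\frac{2+t}{1-c}\le2+\delta.$$
Thus $\re x$ is within distance $\delta$ of $\B$, and $|\im x|\le3\sqrt c\le\delta$ by Lemma \ref{almost}. By Lemma \ref{markov}, $|f_i|\le3$ at all complex points within distance $2\delta$ of $\B$. Therefore $|y_i|^2\le3+t\le4$ for every $i$, and $1+|z|^2\le4N$. Applying Lemma \ref{almost} to $(1,z)$ gives $|\im z|\le4N\sqrt c=\eta_0$. The map $\psi(w)=\re z+w$ is a chart of level $0$, and $z=\psi(i\,\im z)$. The chart is small, because $|F_i\circ\psi|\le9+3$ on $B(\delta)$ for every $i$.

Assume now that the claim holds for some $j<L$, and use the notation of Lemmas \ref{curvature} and \ref{newchart}. Write $w=a+ib$ with $a,b$ real, and put $\eta=\eta_j$. By the choice of the parameters, $\eta\le\rho^2/22\le\rho/8$ and $4\eta<\rho_{j+1}$. Since $Q_{j+1}(z)\ne0$ and $G_j(z)$ is almost real, so is $(1,u(w))$. As $|u(w)|\le2$, Lemma \ref{almost} gives
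$$|\im u(w)|\le5\sqrt c\le\eta.$$
The function $\zeta\mapsto u(a+\zeta b)$ is holomorphic and bounded by $2$ on the disc of radius $R=3\rho/(8\eta)\ge3$. By Cauchy's inequalities, for $|\zeta|\le1$,
$$|u(a+\zeta b)-u(a)-\zeta\,Du(a)b|\le3R^{-2}\le22\eta^2/\rho^2\le\eta.$$
The vectors $u(a)$ and $Du(a)b$ are real. Taking imaginary parts at $\zeta=i$, we find $|Du(a)b|\le2\eta$. Hence $|u(a+isb)-u(a)|\le3\eta$ for $0\le s\le1$. Together with $\|J\|\le5/4$, this yields
\begin{equation}\label{eq:segment}
|\Phi'(a+isb)-\Phi'(a)|\le4\eta=\eta_{j+1}<\rho_{j+1}\qquad(0\le s\le1).
\end{equation}

Let $\pi$ and $\chi$ be given by Lemma \ref{newchart} for the point $a$, and let $\psi'=\psi\circ\chi$. By (\ref{eq:segment}), $\pi(a+isb)$ lies in the domain of $\chi$. The set of $s\in[0,1]$ such that $\chi(\pi(a+isb))=a+isb$ is closed and contains $0$. It is also open, since $\pi$ is injective near every point in the image of $\chi$. So it contains $1$. This means that $z=\psi'(w')$, where $w'=\pi(w)$ and $|w'|\le\eta_{j+1}$.

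It remains to see that $\psi'$ is small. The entries of $F/t_j$ are coordinates of $\Phi_{j+1}$, and $\Phi_{j+1}\circ\psi'$ is Lipschitz with constant $5/4$. Therefore, on $B(\rho_{j+1})$,
$$|F\circ\psi'|\le|F(z)|+\tfrac52\rho_{j+1}t_j\le\tfrac14t_{j+1}+\tfrac52\delta t_j\le t_{j+1}.$$
\end{proof}

\subsection{From the separation to the bounds}\label{sec:bounds}

We begin with the degree estimate which was left pending.

\begin{proof}{Proof of Lemma \ref{degrees}.}
The case $j=0$ is clear. Assume that the entries of $(Q_j,Q_j\Phi_j)$ are polynomials of degree at most $K$, where $K\ge d$. Then $P=Q_j^2J_j$ is a polynomial matrix of degree at most $2K$, we have $\Delta_j=\det(P^TP)$, and
$$(J_j^TJ_j)^{-1}J_j^T=\frac{Q_j^2\,{\rm adj}(P^TP)\,P^T}{\Delta_j}.$$
The numerator and the denominator have degree at most $4NK$. By induction on $k$, the entries of $\Delta_j^{2k}\nabla_j^kF$ are polynomials of degree at most $d+8NKk$. So the entries of $(Q_{j+1},Q_{j+1}\Phi_{j+1})$ are polynomials of degree at most $K+d+8NKr\le10NrK$.
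\end{proof}

We use Skoda's division theorem \cite[Th\'eor\`eme 1]{Sko} in the following form. Let $g=(g_1,\dots,g_M)$, with $M>N$, be entire functions on $\C^N$, not all zero. Let $\varphi$ be plurisubharmonic and let $k>N$. If $v$ is entire and the integral on the right below is finite, then $v=\sum g_ih_i$ with entire functions $h_i$ such that
\begin{equation}\label{eq:skoda}
\int_{\C^N}|h|^2\,|g|^{-2k}e^{-\varphi}\le\frac{k}{k-N}\int_{\C^N}|v|^2\,|g|^{-2k-2}e^{-\varphi}.
\end{equation}

The next proposition converts an inequality on $\C^N$ into a sum of squares. Its degree bound depends neither on the coefficients nor on the number $M$.

\begin{proposition}\label{complexsos}
Let $g=(g_1,\dots,g_M)$, with $M>N$, be real polynomials of degree at most $K$ in $N$ variables, not all zero, and let $s=g\cdot g$. Let $\nu\ge1$ be an integer and let $p$ be a real polynomial such that $|p|\le|g|^\nu$ on $\C^N$. Then there is a nonzero sum of squares $\beta$ of degree at most $4N\nu K$ such that $\beta\,(2s^\nu-p^2)$ is a sum of squares.
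\end{proposition}

\begin{proof}{Proof.}
Take $\varphi=(N+1)\log(1+|z|^2)$. For a positive integer $k$, let $\cH_k$ be the space of real entire functions $v$ such that
$$\|v\|_k^2=\int_{\C^N}|v|^2\,|g|^{-2k}e^{-\varphi}<\infty.$$
The function $|g|^2$ is at most a constant times $(1+|z|^2)^K$, so the elements of $\cH_k$ are polynomials of degree at most $kK$. Thus $\cH_k$ is a finite-dimensional Euclidean space. It is nonzero, since it contains every $g_i^k$. Let $\beta_k$ be the sum of the squares of the elements of an orthonormal basis. This polynomial does not depend on the basis.

Write $a\succeq b$ when $a-b$ is a sum of squares. Let $T$ be a linear map to $\cH_k$ from a Euclidean space with orthonormal basis $(e_\alpha)$. If $(v_\gamma)$ is an orthonormal basis of eigenvectors of $TT^*$, with eigenvalues $\mu_\gamma$, then
\begin{equation}\label{eq:gram}
\sum_\alpha(Te_\alpha)^2=\sum_\gamma\mu_\gamma v_\gamma^2.
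\end{equation}
We apply this to two maps. Multiplication by $p$ maps $\cH_k$ to $\cH_{k+\nu}$ with norm at most $1$, so
$$\beta_{k+\nu}\succeq p^2\beta_k.$$
Next, for $k>N$, consider $T:\cH_k^M\to\cH_{k+1}$ given by $T(h)=\sum g_ih_i$. By (\ref{eq:skoda}), every $v\in\cH_{k+1}$ has a preimage $h$ with $\|h\|_k^2\le\frac k{k-N}\|v\|_{k+1}^2$. Indeed, replacing $h(z)$ by $\frac12(h(z)+\overline{h(\bar z)})$ makes it real and does not increase its norm. From $\|v\|_{k+1}^2=\langle h,T^*v\rangle$ we see that the eigenvalues of $TT^*$ are at least $1-N/k$. By (\ref{eq:gram}),
$$s\,\beta_k\succeq(1-N/k)\,\beta_{k+1}.$$

Take $k=2N\nu$ and use the last relation $\nu$ times. Since $s$ is a sum of squares and $(1-\frac1{2\nu})^\nu\ge\frac12$, we obtain $2s^\nu\beta_k\succeq\beta_{k+\nu}\succeq p^2\beta_k$. So $\beta=\beta_k$ has the required properties.
\end{proof}

The multiplier obtained in this way may vanish modulo the equations $F_i=0$. We get around this by translating it. Let $\Sigma_k$ be the convex cone of the polynomials which are congruent, modulo the ideal $(F_0,\dots,F_m)$, to a sum of squares of degree at most $k$.

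\begin{lemma}\label{translate}
Let $R\in\R[z]$ have degree at most $4d$ and be congruent to a negative constant modulo $(F_0,\dots,F_m)$. If $\sigma\ne0$ and $\sigma R$ are sums of squares of degree at most $D$, then $-1\in\Sigma_{D+8d^2}$.
\end{lemma}

\begin{proof}{Proof.}
The equation $F_0=0$ gives $1-x_i^2\in\Sigma_2$. For polynomials $a,b$ and positive constants $A,B$ we have
$$AB-a^2b^2=B(A-a^2)+a^2(B-b^2),\qquad A+1\pm2a=(A-a^2)+(a\pm1)^2.$$
Applied to the monomials in $x$, these identities show that $A-f_i\in\Sigma_{2d}$ for $A$ large, that is, $A-y_i^2\in\Sigma_{2d}$. Applied to the monomials in $z$, they then show that $A\pm a\in\Sigma_{8d^2}$ for every monomial $a$ of degree at most $4d$ and $A$ large. Thus $\Sigma_{8d^2}$ contains every polynomial of degree at most $4d$ which is close enough to a given positive constant.

Let $R$ be congruent to $-2\gamma$, with $\gamma>0$. For all small $v\in\R^N$, the polynomial $-R(z+v)-\gamma$ is congruent to $\gamma+R(z)-R(z+v)$, and so it lies in $\Sigma_{8d^2}$. Multiplying it by $\sigma(z+v)$ and adding $(\sigma R)(z+v)$, we get $-\sigma(z+v)\in\Sigma_{D+8d^2}$.

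Let $q^2\ne0$ be one of the squares in $\sigma$. Then $-q(z+v)^2\in\Sigma_{D+8d^2}$ for all small $v$. The linear span of these translates of $q$ contains all the derivatives of $q$, and hence the constant $1$. Write $1=\sum a_iq(z+v_i)$. By Lagrange's identity, $(\sum a_i^2)\sum q(z+v_i)^2-1$ is a sum of squares of degree at most $D$, and the lemma follows.
\end{proof}

We have now all the ingredients for our main theorem.

\begin{proof}{Proof of Theorem \ref{main}.}
Consider the tensor products
$$g'=G_0\otimes\dots\otimes G_{L+1},\qquad g=g'\otimes(t,F),$$
and let $s'=g'\cdot g'=\prod_j(G_j\cdot G_j)$ and $s=g\cdot g=s'\,(t^2+F\cdot F)$. We have $|g'|=\prod_j|G_j|$ and $|g|^2=|g'|^2(t^2+|F|^2)$. By Lemma \ref{degrees}, the entries of $g$ have degree at most $K=2d(10Nr)^L$. Let
$$\mu=\lceil1/c\rceil+1,\qquad p=2t^2s's^{\mu-1}.$$

We claim that $|p|\le|g|^{2\mu}$ on $\C^N$. At every point, $|s'|\le|g'|^2$ and $|s|\le|g|^2$. Where $|F|\ge t$ we also have $2t^2|s'|\le|g|^2$, and the claim follows. Where $|F|\le t$, Proposition \ref{separation} gives $|s|\le(1-c)|g|^2$, and so $|p|\le2(1-c)^{\mu-1}|g|^{2\mu}\le|g|^{2\mu}$.

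Let $\beta$ be given by Proposition \ref{complexsos} with $\nu=2\mu$. Then
$$\beta\,(2s^{2\mu}-p^2)=\sigma R,\qquad\hbox{where}\quad\sigma=2\beta s'^2s^{2\mu-2},\quad R=(t^2+F\cdot F)^2-2t^4.$$
Both $\sigma\ne0$ and $\sigma R$ are sums of squares of degree at most $D=10N\mu K$, and $R$ is congruent to $-t^4$. Since $8d^2\le D$, Lemma \ref{translate} gives polynomials $q_\alpha$ of degree at most $D$ such that
$$-1\equiv\sum_\alpha q_\alpha^2\pmod{(F_0,\dots,F_m)}.$$

The ring $\R[x,y]/(F_0,\dots,F_m)$ is a free $\R[x]$-module with basis $y_I=\prod_{i\in I}y_i$, for $I\subset\{0,\dots,m\}$. Write $q_\alpha\equiv\sum_Iq_{\alpha,I}(x)\,y_I$. Comparing the coefficients of $y_\emptyset$, we obtain
$$-1=\sum_I\Big(\sum_\alpha q_{\alpha,I}^2\Big)\prod_{i\in I}f_i.$$
If each $y_i$ is given weight $d/2$, replacing $y_i^2$ by $f_i$ does not increase weighted degrees. So the degree of every term is at most
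\begin{equation}\label{eq:explicit}
dD\le\frac{60Nd^2(10Nr)^L}{c}\le5\cdot10^5\,N^3d^2\,\delta^{-4}\,(768Nr)^{5L}.
\end{equation}

Finally, let $\ell=\log(3/\varepsilon)$ and $X=\sqrt{\ell\log(N\ell)}$, and choose $L=\lceil\sqrt{\ell/\log(N\ell)}\,\rceil$, so that $L\le2\sqrt\ell$. The following estimates hold:
\begin{itemize}
\item $\log(1/\delta)\le\log(240Nd^2)+\ell/L=O(\log(Nd)+X)$.
\item $r=O(\ell^{3/2}\log(Nd))$, and hence $\log(768Nr)=O(\log(N\ell)+\log\log(3d))$.
\item $L\log(N\ell)\le X+\log(N\ell)=O(X+\log N)$.
\item $L\log\log(3d)\le L\log(N\ell)$ if $\log(3d)\le N\ell$. Otherwise $L\le2\sqrt{\log(3d)}$, and $L\log\log(3d)=O(\log d)$.
\end{itemize}
Therefore the logarithm of the bound (\ref{eq:explicit}) is $O(\log(Nd)+X)$, as claimed.
\end{proof}

\begin{remark}
Equations can be included in Theorem \ref{main} as pairs of inequalities. The theorem also covers positivity on a set. Let $f$ have degree at most $d$, with $|f|\le1$ on $\B$, and assume that $f\ge\varepsilon$ on $\{x\in\B\mid f_1(x)>-\varepsilon,\dots,f_m(x)>-\varepsilon\}$. Adding $-f$ to the list gives an identity $\tau f=1+\tau'$, with $\tau$ and $\tau'$ in the preordering generated by $f_0,\dots,f_m$, whose terms have degree at most $\mathcal D(n+m+2,d,\varepsilon)$.
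\end{remark}

\section{Bounds for the denominators in Hilbert's 17th problem}\label{sec:hilbert}

We now apply Theorem \ref{main} to the system which says that a form is nonpositive at some point of the unit sphere, and we homogenize the resulting identity.

\begin{proof}{Proof of Theorem \ref{hilbert}.}
Let $f_1=|x|^2-1$ and $f_2=-f$. Both are bounded by $1$ in absolute value on $\B$. Let $x\in\B$. If $|x|^2\le1-1/d$, then $f_1(x)\le-1/d$. Otherwise $f(x)\ge(1-1/d)^{d/2}\varepsilon\ge\varepsilon/2$. So Theorem \ref{main} applies with $\varepsilon/d$ in place of $\varepsilon$. Restricting its identity to the sphere, we get
$$\sigma f=1+\tau\qquad\hbox{on }\{|x|=1\},$$
where $\sigma$ and $\tau$ are sums of squares of degree at most $D=\mathcal D(n+3,d,\varepsilon/d)$.

Average this identity over $x\mapsto\pm x$. Each square $q^2$ is replaced by $a^2+b^2$, where $a$ and $b$ are the even and odd parts of $q$, and $b^2=\sum(x_ib)^2$ on the sphere. So we may assume that only squares of even polynomials of degree at most $2k$ occur, where $4k\le D+6$. Homogenizing these polynomials to degree $2k$ with powers of $|x|^2$, we may assume that $\sigma$ and $\tau$ are sums of squares of forms of degree $2k$. Then
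$$\sigma f=|x|^d\big(|x|^{4k}+\tau\big),$$
because both sides are forms of degree $4k+d$ which agree on the sphere. Hence $\sigma f$ is a sum of squares and $\sigma$ is positive definite.

Replacing $\varepsilon$ by $\varepsilon/d$ replaces $\ell$ by $\ell+\log d$ in (\ref{eq:D}). If $\log d\le\ell$, the square root changes by a bounded factor, and otherwise it is $O(\log(nd))$. So $D+6\le\mathcal D(n,d,\varepsilon)$ once $C$ is increased.
\end{proof}

Let $p$ be a form of even degree $d\ge2$ in $n\ge2$ variables, and let $p_{\min}$ be its minimum on the unit sphere. Let $p_k$ be the supremum of the numbers $\lambda$ for which there is a nonzero form $\sigma$ of degree at most $k$ such that $\sigma$ and $\sigma\,(p-\lambda|x|^d)$ are sums of squares. For each $\lambda$ this is a semidefinite feasibility problem, and clearly $p_k\le p_{\min}$.

\begin{corollary}\label{rate}
There are absolute constants $c_1,C_1>0$ such that, if $|p|\le1$ on the unit sphere and $k\ge(nd)^{C_1}$, then
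$$p_{\min}-p_k\le\exp\Big(-c_1\,\frac{(\log k)^2}{\log(n\log k)}\Big).$$
\end{corollary}

\begin{proof}{Proof.}
Let $\varepsilon$ be the right-hand side. The form $\frac13\big(p-(p_{\min}-\varepsilon)|x|^d\big)$ takes values in $[\varepsilon/3,1]$ on the sphere. Let $\ell=\log(9/\varepsilon)$. For $c_1$ small and $C_1$ large we have $\ell\le(\log k)^2$, and hence
$$\ell\log(n\ell)\le2c_1(\log k)^2+6\log(n\log k).$$
For suitable $c_1$ and $C_1$ this gives $\mathcal D(n,d,\varepsilon/3)\le k$, and Theorem \ref{hilbert} applies.
\end{proof}

\begin{remark}
Let $f$ be a positive definite form of degree $d$ with integer coefficients of absolute value at most $H$, and let $\tilde H=\max\{H,2n+2\}$. By \cite[Theorem 1]{JPT}, its minimum on the sphere is at least $(2^{4-n/2}\tilde Hd^n)^{-n2^nd^n}$. After normalizing $f$, we may therefore take $\ell=O(\Lambda)$, where $\Lambda=n(2d)^n\log(\tilde Hd^n)$. Reznick's theorem then gives a multiplier of degree $\exp(O(\Lambda))$, and Theorem \ref{hilbert} gives one of degree $\exp(O(\sqrt{\Lambda\log\Lambda}))$.
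\end{remark}

\begin{remark}\label{open}
We do not know whether our bounds are sharp. Blekherman, Gouveia and Pfeiffer \cite{BGP} showed that the degree of the multipliers for quartics must grow at least linearly with $n$. This is compatible with a bound polynomial in $n$, $d$ and $\log(1/\varepsilon)$, and even with one polynomial in $n$ and $d$ alone, and we prove neither. The loss in our argument occurs in the magnifications, where each of the $L$ steps multiplies the degree and divides the radius by a factor of order $Nr$. Proposition \ref{complexsos} costs only a polynomial factor, so a more economical construction with the property in Proposition \ref{separation} would improve both theorems directly.
\end{remark}

\end{document}
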